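\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{observation}[lemma]{Observation}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{problem}[lemma]{Problem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{fact}[lemma]{Fact}

\newcommand{\Hdir}{\vec{H}}
\newcommand{\FH}{F_{\vec{H}}}
\newcommand{\fw}{\mathrm{fw}}
\newcommand{\dfw}{\mathrm{dfw}}
\newcommand{\adw}{\mathrm{adw}}
\newcommand{\subw}{\mathrm{subw}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sW}{\#\mathrm{W}[1]}

\title{A Dichotomy for Counting Homomorphisms in Degenerate Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

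\begin{document}
\maketitle

\begin{abstract}
We study the time needed to count the homomorphisms from a fixed graph $H$ to an $n$-vertex graph of bounded degeneracy. Bera, Gishboliner, Levanzov, Seshadhri and Shapira determined when near-linear time suffices, and asked whether in general the exponent must grow with the DAG treewidth of $H$. Bressan and Roth asked whether the exponent is governed by the induced grid minors of $H$.

We answer both questions in the negative and identify the right parameter, which we call the \emph{DAG flow width}. If $H$ has DAG flow width $w$, then its homomorphisms can be counted in time $n^{O(w\log 2w)}$, and every recursively enumerable class of patterns on which $w$ is unbounded is $\sW$-hard. For monotone arithmetic circuits we prove an unconditional lower bound of $n^{\Omega(w)}$, and in that model neither bound can be improved as a function of $w$. Our algorithm also settles the counting analogue of Marx's theorem on constraint satisfaction with unbounded arity: counting solutions is fixed-parameter tractable for every class of hypergraphs of bounded submodular width.
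\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\hom(H,G)$ denote the number of homomorphisms from a graph $H$ to a graph $G$. These numbers are the basic quantities in subgraph counting. The number of copies, or of induced copies, of a pattern is a linear combination of them, and is as hard to compute as the hardest term \cite{CDM}. We are interested in the case where $G$ is \emph{$\kappa$-degenerate} for a constant $\kappa$, meaning that $G$ has an acyclic orientation with all out-degrees at most $\kappa$. The study of this case goes back to Chiba and Nishizeki \cite{CN}.

Define the \emph{exponent} $\xi(H)$ to be the infimum of all $\alpha\ge1$ such that, for every fixed $\kappa$, one can compute $\hom(H,G)$ in time $O(n^\alpha)$ for $n$-vertex $\kappa$-degenerate graphs $G$. Bressan \cite{Bressan} proved that $\xi(H)$ is at most the \emph{DAG treewidth} $\tau_1(H)$. The main theorem of Bera, Gishboliner, Levanzov, Seshadhri and Shapira \cite{BGLSS} (see also \cite{BPS}) is a converse at the bottom of the scale: under the Triangle Detection Conjecture, near-linear time is possible only if $\tau_1(H)=1$. They asked whether a converse holds further up.

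\begin{problem}[\cite{BGLSS}]\label{prob:tau}
Is there a function $f$ tending to infinity such that $\xi(H)\ge f(\tau_1(H))$ for all $H$?
\end{problem}

For a class $\cC$ of graphs, let $\#\textsc{Hom}_{\textsc d}(\cC)$ be the problem of computing $\hom(H,G)$ for given $H\in\cC$ and $G$, parameterized by $|V(H)|$ plus the degeneracy of $G$. Bressan and Roth \cite{BR} classified the corresponding problems for copies and for induced copies. For homomorphisms they proved $\sW$-hardness when $\cC$ has unbounded induced grid minors, and left the converse as their main open problem.

\begin{problem}[\cite{BR}]\label{prob:grid}
Is $\#\textsc{Hom}_{\textsc d}(\cC)$ fixed-parameter tractable whenever some grid is not an induced minor of any graph in $\cC$?
\end{problem}

Later work gave faster algorithms for cycles \cite{GLSY} and for small patterns \cite{PS,KKP}. Bressan, Lanzinger and Roth \cite{BLR} related the directed version of the problem to counting solutions of constraint satisfaction problems of unbounded arity, whose classification has itself been open.

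In this paper we classify $\#\textsc{Hom}_{\textsc d}(\cC)$ completely, and solve both problems along the way. A refutation of the Exponential Time Hypothesis has recently been announced (see the discussion in \cite{Lanzinger}), and we make no use of that hypothesis. Our hardness results are unconditional reductions. To turn them into lower bounds on $\xi$ it is enough to assume the following non-uniform version of $\mathrm{FPT}\ne\sW$.

\begin{conjecture}\label{conj:clique}
For every $\alpha$ there is $j$ such that the $j$-cliques of an arbitrary $n$-vertex graph cannot be counted in time $O(n^\alpha)$.
\end{conjecture}

\subsection{Reachability hypergraphs and flow width}

Logarithms are to base $2$. In a hypergraph $F$, edges are non-empty and every vertex lies in an edge. Two vertices are \emph{adjacent} if they lie in a common edge. Paths, connected sets and components refer to this adjacency relation, and a single vertex counts as a path. A \emph{tree decomposition} of $F$ is a tree whose nodes carry subsets of $V(F)$, called bags, such that every edge lies in a bag and the bags containing any given vertex form a subtree.

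Let $\Hdir$ be an acyclic orientation of $H$, and let $R(v)$ be the set of vertices reachable from $v$, including $v$. The \emph{reachability hypergraph} $\FH$ has vertex set $V(H)$ and one edge $R(s)$ for each source $s$. In these terms, $\tau_1(H)$ is the least $t$ such that every $\FH$ has a tree decomposition whose bags are unions of at most $t$ edges. Our parameter measures instead how well traffic can be routed through $\FH$.

\begin{definition}[flow width]\label{def:fw}
A \emph{flow} in a hypergraph $F$ is a random path $P$ whose first and last vertices are independent and identically distributed. Its \emph{congestion} is $\max_{e\in E(F)}\Pr[P\cap e\ne\emptyset]$. The \emph{flow width} $\fw(F)$ is the reciprocal of the minimum congestion of a flow in $F$. The \emph{DAG flow width} of a graph $H$ is $\dfw(H)=\max_{\Hdir}\fw(\FH)$, the maximum being over all acyclic orientations.
\end{definition}

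The minimum exists by compactness, and $\fw(F)\ge1$. A flow stays inside one component, so $\fw(F)$ is the maximum flow width of a component of $F$. Flows of this kind have been used to prove lower bounds in \cite{Marx10,Marx13,CDNW}. We will see in Section~\ref{sec:general} that $\dfw(H)\le2\tau_1(H)$.

\begin{observation}\label{obs:up}
If $X$ is connected in $\FH$, then $X^\uparrow=\{v:R(v)\cap X\ne\emptyset\}$ is connected in $H$ and meets the same edges of $\FH$ as $X$. Hence $\fw(\FH)$ does not change if flows are required to use paths of $H$.
\end{observation}
\begin{proof}
Every vertex of $X^\uparrow$ is joined to $X$ by a directed path inside $X^\uparrow$. If $u,v\in X\cap R(s)$, then the directed paths from $s$ to $u$ and to $v$ lie in $X^\uparrow$. So $X^\uparrow$ is connected in $H$. If $v\in R(s)\cap X^\uparrow$, then $R(s)\supseteq R(v)$ meets $X$. Finally, every path of $H$ is a path of $\FH$.
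\end{proof}

\subsection{Main result: the exponent of homomorphism counting}

Our lower bound compares $H$ with a generic counting problem. A \emph{$k$-system of arity $L$} consists of a set $Y=Y_1\cup\dots\cup Y_k$ of Boolean variables, where $|Y_i|\le L$, and an arbitrary constraint on each $Y_i$, given by its truth table. Let $\sigma(k)$ be the infimum of all $\alpha\ge1$ such that the solutions of such systems can be counted in time $O(2^{\alpha L})$, for fixed $k$. Exhaustive search gives $\sigma(k)\le k$. Counting $j$-cliques is a special case with $k=\binom j2$ and $L=2\lceil\log n\rceil$, so Conjecture~\ref{conj:clique} implies that $\sigma(k)\to\infty$.

\begin{theorem}[Main result]\label{thm:main}
There is an absolute constant $\lambda$ such that every graph $H$, with $w=\dfw(H)$, satisfies
\[
\tfrac1{16}\,\sigma\big(\lceil w/16\rceil\big)\ \le\ \xi(H)\ \le\ \lambda\, w\log(2w).
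\]
\end{theorem}

Both bounds are effective, which gives the following characterization.

\begin{corollary}\label{cor:dich}
Let $\cC$ be a class of graphs.
\begin{enumerate}
\item $\xi$ is bounded on $\cC$ if and only if $\dfw$ is bounded on $\cC$. The ``only if'' direction assumes Conjecture~\ref{conj:clique}.
\item If $\dfw$ is bounded on $\cC$, then $\#\textsc{Hom}_{\textsc d}(\cC)$ is fixed-parameter tractable. If $\dfw$ is unbounded on $\cC$ and $\cC$ is recursively enumerable, then it is $\sW$-hard under parameterized Turing reductions.
\end{enumerate}
\end{corollary}

If $\sigma(k)=\Omega(k)$, then Theorem~\ref{thm:main} determines every exponent up to a factor $O(\log 2w)$. We do not know whether $\sigma$ grows linearly. For algorithms that, like ours and Bressan's, only add and multiply partial counts, we need no assumption. Consider the polynomial
\[
\Hom_{H,G}=\sum_{\varphi}\ \prod_{v\in V(H)}x_{v,\varphi(v)},
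\]
where $\varphi$ ranges over the homomorphisms from $H$ to $G$. A \emph{monotone circuit} is an arithmetic circuit of fan-in two whose constants are non-negative.

\begin{theorem}\label{thm:mono}
Let $w=\dfw(H)$. For fixed $\kappa$ and every $n$-vertex $\kappa$-degenerate graph $G$, the polynomial $\Hom_{H,G}$ has a monotone circuit of size $O(n^{\lambda w\log(2w)})$. If $w>32$, then for infinitely many $n$ there is an $n$-vertex $|V(H)|$-degenerate graph $G$ for which every such circuit has size $\Omega(n^{w/1152})$.
\end{theorem}

Both exponents in Theorem~\ref{thm:mono} are best possible as functions of $w$, up to constant factors; see Section~\ref{sec:mono}. For circuit lower bounds in the related setting of join queries, see \cite{FKZ,BV,SV}.

We now describe the two halves of the proof of Theorem~\ref{thm:main}. An \emph{$F$-instance} consists of a \emph{table} $T_e$ of assignments to $e$ for each $e\in E(F)$. A \emph{solution} is an assignment to $V(F)$ whose restriction to every edge $e$ lies in $T_e$. Computing $\hom(H,G)$ in a degenerate graph reduces to counting solutions of $\FH$-instances with tables of size $O(n)$ \cite{Bressan,BLR}. So the upper bound follows from the next lemma.

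\begin{lemma}\label{lem:alg}
There is an algorithm which, given $F$ and an $F$-instance with tables of size at most $N\ge2$, counts the solutions in time $f(F)\cdot N^{O(w\log2w)}$. Here $w=\fw(F)$ and $f$ is computable.
\end{lemma}

As in Marx's algorithm for the decision problem \cite{Marx13}, we split the instance into pieces and use a different tree decomposition for each piece. Marx's pieces are defined by new constraints on sets that need not lie in an edge. The decomposition chosen for a piece may be unable to enforce these constraints. This is harmless for decision, but in counting it causes solutions to be counted more than once. We split only the given tables, according to degrees inside each table, as in \cite{JR} (see also \cite{FAQAI}). Such a split is enforced by every tree decomposition, but it does not yield a submodular function on $V(F)$. Our main observation is that submodularity is not needed. The structural part of Marx's argument can be run with a much weaker object, which we call a \emph{cost function}. We combine this with a net argument and Bourgain's embedding theorem to lose only a factor $\log 2w$, however large $F$ is.

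For the lower bound, we show that large flow width provides many edges in which information can be gathered simultaneously.

\begin{definition}[hubs]
A hypergraph $F$ \emph{has $k$ hubs} if there are edges $e_1,\dots,e_k$, not necessarily distinct, and a random tuple $(P_1,\dots,P_k)$ of paths with a common last vertex, such that $P_i$ always meets $e_i$, and $\sum_{i=1}^k\Pr[P_i\cap e\neq\emptyset]\le16$ for every $e\in E(F)$.
\end{definition}

\begin{lemma}\label{lem:hubs}
Every hypergraph $F$ has $\lceil\fw(F)/16\rceil$ hubs.
\end{lemma}

If $\FH$ has $k$ hubs, then any $k$-system can be simulated by $H$: we check one constraint at each hub and send the variables along the paths. Lemma~\ref{lem:hubs} plays the role of the highly connected cliques of \cite{Marx13} and of the clique embeddings of \cite{Lanzinger}. Its advantage is that the number of hubs is linear in the width while the load is constant.

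\subsection{DAG treewidth and induced grid minors}

With Theorem~\ref{thm:main} in hand, Problems~\ref{prob:tau} and~\ref{prob:grid} become combinatorial questions. The first has an unconditional negative answer.

\begin{theorem}\label{thm:tau}
There are graphs $H_1,H_2,\dots$ with $\tau_1(H_d)\ge(d+1)/2$ and $\dfw(H_d)=O(1)$. In particular, $\xi(H_d)$ is bounded by an absolute constant.
\end{theorem}

The proof shows that some reachability hypergraph of $H_d$ even has fractional hypertree width at least $(d+1)/2$. So the algorithm of \cite{BLR} also has unbounded exponent on these graphs. The construction is inspired by Marx's hypergraphs of bounded adaptive width and unbounded fractional hypertree width \cite{Marx11}. The additional difficulty is that all orientations must be handled.

Problem~\ref{prob:grid} has a negative answer as well, unless $\mathrm{FPT}=\sW$. The graphs we use were constructed, for another purpose, by Bonamy et al.\ \cite{Bonamy}.

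\begin{theorem}\label{thm:grid}
There is a computable class $\cC$ of graphs, none of which has the $5\times5$ grid as an induced minor, such that $\#\textsc{Hom}_{\textsc d}(\cC)$ is $\sW$-hard.
\end{theorem}

\subsection{Counting solutions in general hypergraphs}

Call $b:2^{V(F)}\to\mathbb R$ \emph{edge-dominated} if it is monotone, $b(\emptyset)=0$, and $b(e)\le1$ for all $e\in E(F)$. The \emph{submodular width} $\subw(F)$ is the least $t$ such that for every edge-dominated submodular $b$, some tree decomposition satisfies $b(B)\le t$ for all bags $B$. The \emph{adaptive width} $\adw(F)$ is defined in the same way with modular $b$.

Marx \cite{Marx13} showed that deciding whether an $F$-instance has a solution is fixed-parameter tractable when $\subw(F)$ is bounded, and that $\subw(F)=O(\adw(F)^4)$. His matching hardness result assumed the Exponential Time Hypothesis. Lanzinger \cite{Lanzinger} recently replaced it by $\mathrm W[1]$-hardness. He also proved that bounded submodular width suffices for \emph{counting} in classes of bounded incidence degeneracy or bounded independence number, and noted that the general case is open. We settle it.

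\begin{theorem}\label{thm:csp}
Every hypergraph $F$, with $w=\fw(F)$, satisfies
\[
w/4\le\adw(F)\le\subw(F)=O(w\log2w).
\]
Counting the solutions of $F$-instances with $F\in\mathcal F$, parameterized by the size of $F$, is fixed-parameter tractable if the class $\mathcal F$ has bounded submodular width. Otherwise it is $\sW$-hard, provided that $\mathcal F$ is recursively enumerable.
\end{theorem}

In particular, $\subw(F)=O(\adw(F)\log(2\,\adw(F)))$. The new part of the dichotomy in Theorem~\ref{thm:csp} is the algorithm; the hardness part is the counting version of Lanzinger's theorem.

\paragraph{Some Open Questions}
Because of the constant factors, Theorem~\ref{thm:main} says nothing about very small exponents. It does not recover the exact threshold for linear time from \cite{BGLSS}, and the question asked there about quadratic time remains open. It would also be interesting to know whether the exponent in Lemma~\ref{lem:alg} can be lowered to $O(\subw(F))$.

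\paragraph{Paper organization}
Section~\ref{sec:dec} contains the decomposition lemma for cost functions, and Section~\ref{sec:alg} derives Lemma~\ref{lem:alg} from it. In Section~\ref{sec:hard} we prove Lemma~\ref{lem:hubs} and complete the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:dich}. Theorem~\ref{thm:mono} is proved in Section~\ref{sec:mono}, Theorems~\ref{thm:tau} and~\ref{thm:grid} in Section~\ref{sec:ex}, and Theorem~\ref{thm:csp} in Section~\ref{sec:general}.

\section{Tree Decompositions Adapted to a Cost Function}\label{sec:dec}

Throughout this section $F$ is a connected hypergraph, $V=V(F)$ and $w=\fw(F)$. For $X\subseteq V$, let $\Gamma(X)$ be the set of vertices outside $X$ with a neighbour in $X$, and let $E_X$ be the set of edges meeting $X$. For a linearly ordered set $Z$, let $Z_{<v}$ be the set of elements preceding $v$.

\begin{definition}\label{def:cost}
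A \emph{cost function} on $F$ assigns a number $c(v\mid Z)\ge0$ to each $v\in V$ and $Z\subseteq V\setminus\{v\}$, subject to two conditions.
\begin{enumerate}
\item[\textup{(C1)}] If $Z\cap\Gamma(v)\subseteq Z'$, then $c(v\mid Z')\le c(v\mid Z)$.
\item[\textup{(C2)}] If $Z$ is an ordered subset of an edge, then $\sum_{v\in Z}c(v\mid Z_{<v})\le1$.
\end{enumerate}
The \emph{cost} $c(Z)$ of a set $Z\subseteq V$ is the minimum of $\sum_{v\in Z}c(v\mid Z_{<v})$ over all orderings of $Z$.
\end{definition}

The cost of a set is modelled on the function $b^*$ of \cite[Section 5]{Marx13}. A \emph{fractional independent set} is a function $\mu:V\to\mathbb R_{\ge0}$ with $\mu(e)=\sum_{v\in e}\mu(v)\le1$ for every edge $e$.

\begin{fact}\label{fact:cost}
Let $c$ be a cost function.
\begin{enumerate}
\item $c(\{v\})\le1$, and $c(Z\cup Z')\le c(Z)+c(Z')$.
\item For every ordered set $Z$, setting $\mu(v)=c(v\mid Z_{<v})$ on $Z$ and $\mu=0$ elsewhere gives a fractional independent set.
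\end{enumerate}
\end{fact}
\begin{proof}
The bound $c(\{v\})\le1$ is a case of (C2). For the union, list $Z$ in an optimal order, then list $Z'\setminus Z$ as in an optimal order of $Z'$, and apply (C1). For Item 2, (C1) and (C2) give $\mu(e)\le\sum_{v\in e\cap Z}c(v\mid e\cap Z_{<v})\le1$.
\end{proof}

The goal of this section is the following statement.

\begin{lemma}\label{lem:dec}
For every cost function $c$, there is a tree decomposition of $F$ in which every bag is contained in a set of cost $O(w\log2w)$.
\end{lemma}

We need two tools. The first is Marx's rounding argument \cite[Section 5]{Marx13}. Since he states it for submodular functions, we prove the version for cost functions in the appendix.

\begin{lemma}\label{lem:round}
Let $c$ be a cost function, let $s$ be a probability distribution on $E(F)$ with full support, and put $x(v)=s(E_{\{v\}})$. Let $g:V\to\mathbb R$ satisfy $|g(u)-g(v)|\le x(u)+x(v)$ for all adjacent $u,v$. Then there are sets $S_t\subseteq V$, $t\in\mathbb R$, such that every component of $F-S_t$ lies in $\{g<t\}$ or in $\{g>t\}$, and $\int_{\mathbb R}c(S_t)\,dt\le60$.
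\end{lemma}

The second is Bourgain's embedding theorem, in its standard form with distances to random subsets.

\begin{lemma}[\cite{Bourgain,LLR}]\label{lem:bourgain}
There is an absolute constant $\lambda_0$ with the following property. For every metric space $(Y,\dist)$ with at most $K$ points, $K\ge2$, there is a random non-empty set $A\subseteq Y$ such that for all $y,y'\in Y$,
\[
\dist(y,y')\le\lambda_0\log K\cdot\Ex_A|\dist(y,A)-\dist(y',A)|.
\]
\end{lemma}

The next lemma is a flow--cut inequality in the style of \cite{LR,LLR}. The support of $\mu$ may be arbitrarily large compared with $w$, so we cannot apply Lemma~\ref{lem:bourgain} to it directly.

\begin{lemma}\label{lem:sep}
There is an absolute constant $\lambda_1$ with the following property. Let $c$ be a cost function and let $\mu$ be a fractional independent set with $K:=\mu(V)>\lambda_1w\log(2w)$. Then there is $S\subseteq V$ such that $c(S)<K$, and $c(S)+\mu(C)<K$ for every component $C$ of $F-S$.
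\end{lemma}

\begin{proof}
Call such a set $S$ \emph{good}. We assume that $K\ge8$ and that no set is good, and show that $K=O(w\log K)$. This implies $K=O(w\log2w)$, as required. Put $p=\mu/K$, and let $a,b$ be independent vertices with distribution $p$.

\smallskip\noindent\textbf{Step 1: a metric with large average distance.}
The flows whose ends have distribution $p$ form a non-empty polytope, and each has congestion at least $1/w$. By the minimax theorem, there is a probability distribution on $E(F)$ under which $E_P$ has expected weight at least $1/w$ for every such flow $P$. Let $s$ be the average of this distribution and the uniform one, and put $x(v)=s(E_{\{v\}})$. Every fractional independent set $\nu$ satisfies
\begin{equation}\label{eq:dual}
\sum_v\nu(v)x(v)=\sum_es(e)\nu(e)\le1.
\end{equation}
For $u\ne v$, let $\dist(u,v)$ be the minimum of $s(E_P)$ over all paths $P$ from $u$ to $v$, and let $\dist(v,v)=0$. This is a metric, and $\dist(u,v)\le x(u)+x(v)$ for adjacent $u,v$. Consider the flow that joins $a$ to $b$ by a path minimizing $s(E_P)$. It gives $\Ex\,\dist(a,b)+\sum_vp(v)^2x(v)\ge1/(2w)$. By \eqref{eq:dual}, the sum is at most $1/K$. Thus
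\begin{equation}\label{eq:far}
\Ex\,\dist(a,b)\ge\frac1{2w}-\frac1K.
\end{equation}

\smallskip\noindent\textbf{Step 2: Lipschitz functions are concentrated.}
Let $g:V\to\mathbb R$ be $1$-Lipschitz with respect to $\dist$, and let $S_t$ be the sets given by Lemma~\ref{lem:round}. Put $m(t)=\min\{\mu(g\le t),\mu(g>t)\}$. Every component $C$ of $F-S_t$ has $\mu(C)\le K-m(t)$. As $S_t$ is not good, it follows that $c(S_t)\ge m(t)$. Therefore
\begin{equation}\label{eq:conc}
\Ex|g(a)-g(b)|=2\int p(g\le t)\,p(g>t)\,dt\le\frac2K\int m(t)\,dt\le\frac{120}K.
\end{equation}

\smallskip\noindent\textbf{Step 3: a small net.}
Put $\rho=4/K$ and $U=\{v:x(v)\ge\rho\}$. Order $U$ arbitrarily, and let $\nu$ be the fractional independent set given by Fact~\ref{fact:cost}. By \eqref{eq:dual}, we have $c(U)\le\nu(U)\le1/\rho=K/4$. As $U$ is not good, some component $C$ of $F-U$ has $p(C)\ge3/4$.

We claim that there is a non-empty set $Y\subseteq C$ with $|Y|\le K$ such that $\dist(v,Y)\le4\rho$ for all $v\in C$. If $s(E_C)<\rho$, any single vertex of $C$ will do. Otherwise, call a connected set $Q\subseteq C$ a \emph{cluster} if $\rho\le s(E_Q)<2\rho$. Every $v\in C$ lies in a cluster. Indeed, we can grow a connected subset of $C$ from $\{v\}$ one vertex at a time, and each vertex contributes less than $\rho$. Take a maximal family of clusters $Q_1,\dots,Q_r$ for which the sets $E_{Q_i}$ are pairwise disjoint, and let $Y$ consist of one vertex from each. Then $r\le1/\rho\le K$. For any cluster $Q$, some edge meets both $Q$ and one of the $Q_i$. So $Q\cup Q_i$ is connected and $s(E_{Q\cup Q_i})<4\rho$. This proves the claim.

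Now apply \eqref{eq:conc} to $g=\dist(\cdot,Y)$. If $b\in C$, then $g(a)\le|g(a)-g(b)|+16/K$. Since $a$ and $b$ are independent, we get $\frac34\Ex g(a)\le136/K$, and so
\begin{equation}\label{eq:net}
\Ex\,\dist(a,Y)\le182/K.
\end{equation}

\smallskip\noindent\textbf{Step 4: conclusion.}
Let $a',b'$ be points of $Y$ nearest to $a,b$. For each non-empty $A\subseteq Y$, the function $\dist(\cdot,A)$ is $1$-Lipschitz on $V$. Hence \eqref{eq:conc} and \eqref{eq:net} give $\Ex|\dist(a',A)-\dist(b',A)|\le484/K$. By Lemma~\ref{lem:bourgain}, $\Ex\,\dist(a',b')\le484\lambda_0(\log K)/K$. Using \eqref{eq:net} again, together with \eqref{eq:far}, we obtain
\[
\frac1{2w}\le\frac{365+484\lambda_0\log K}{K}.\qedhere
\]
\end{proof}

We assemble the separators by the recursion used in \cite[Section 5]{Marx13}.

\begin{proof}[Proof of Lemma~\ref{lem:dec}]
Put $K_0=\lambda_1w\log(2w)$, and let $F^*$ be the adjacency graph of $F$. A \emph{guard} of a non-empty connected set $D$ is a set $W$ with $\Gamma(D)\subseteq W\subseteq V\setminus D$ and $c(W)\le K_0+1$. We prove the following by induction on $|D|$. If $D$ has a guard, then $F^*[D\cup\Gamma(D)]$ has a tree decomposition in which some bag contains $\Gamma(D)$ and every bag lies in a set of cost at most $2K_0+2$. The lemma is the case $D=V$, with the empty guard, because every edge of $F$ is a clique of $F^*$ and so lies in a bag.

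Let $W$ be a guard of $D$ of minimum cost. We find a set $S$ meeting $D$, with $c(S)\le K_0+1$, such that every component $D'$ of $F^*[D\setminus S]$ has a guard.

\smallskip\noindent\textbf{Case 1:} $c(W)\le K_0$. Let $S$ consist of any one vertex of $D$. By Fact~\ref{fact:cost}, $W\cup S$ is a guard of each $D'$.

\smallskip\noindent\textbf{Case 2:} $c(W)>K_0$. Order $W$ optimally, and let $\mu$ be the fractional independent set given by Fact~\ref{fact:cost}, so that $\mu(V)=c(W)$. Let $S$ be given by Lemma~\ref{lem:sep}. Fix $D'$, let $C$ be the component of $F-S$ containing it, and put $W'=S\cup(W\cap C)$. This set is disjoint from $D'$. A vertex of $\Gamma(D')\setminus S$ lies in $C$ and outside $D$, hence in $W\cap C$. So $\Gamma(D')\subseteq W'$.

To bound $c(W')$, list $S$ in an optimal order and then $W\cap C$ in the order of $W$. All neighbours of a vertex $v\in W\cap C$ lie in $S\cup C$. So every neighbour of $v$ in $W_{<v}$ precedes $v$ in the new list, and by (C1) the vertex $v$ contributes at most $\mu(v)$. Thus $c(W')\le c(S)+\mu(C)<c(W)$, and $W'$ is a guard of $D'$. Moreover, $S$ meets $D$, since otherwise $D'=D$ and $W'$ contradicts the choice of $W$.

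\smallskip
In both cases, create a root bag $\Gamma(D)\cup(S\cap D)$. It lies in $W\cup S$, which has cost at most $2K_0+2$, and it contains $\Gamma(D')$ for every $D'$. Each $D'$ is smaller than $D$. Take its decomposition from the induction hypothesis, and join a bag containing $\Gamma(D')$ to the root. This gives the required decomposition.
\end{proof}

\section{The Counting Algorithm: Proof of Lemma \ref{lem:alg}}\label{sec:alg}

\begin{proof}[Proof of Lemma~\ref{lem:alg}]
We may assume that no table is empty. We may also assume that $F$ is connected, since the count is multiplicative over components. Below, $f$ denotes various computable functions.

For $t\in T_e$, the \emph{type} of $t$ is the function on the subsets of $e$ given by
\[
X\longmapsto\big\lfloor\log|\{t'\in T_e:t'|_X=t|_X\}|\big\rfloor.
\]
It is non-increasing and takes integer values between $0$ and $\log N$. A \emph{profile} $\theta=(\theta_e)_{e\in E(F)}$ selects, for each edge $e$, a type that occurs in $T_e$. Let $T_e^\theta$ be the set of members of $T_e$ of type $\theta_e$. Every solution of the original instance solves exactly one of the instances $(T_e^\theta)_e$. The number of profiles is at most $(1+\log N)^q\le f(F)N$, where $q=\sum_e2^{|e|}$. So it suffices to count the solutions for one profile $\theta$.

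For $v\notin Z$, define
\[
c(v\mid Z)=\min\Big\{\frac{\theta_e(X)-\theta_e(X\cup\{v\})}{\log N}\ :\ v\in e\in E(F),\ X\subseteq e\cap Z\Big\}.
\]
Condition (C1) holds because every set $X$ in this minimum lies in $Z\cap\Gamma(v)$. For (C2), let $Z$ be an ordered subset of $e$, and use the pair $(e,Z_{<v})$ for each $v\in Z$. The resulting sum telescopes to at most $\theta_e(\emptyset)/\log N\le1$. So $c$ is a cost function.

Call an assignment $\alpha$ to a set $Z$ \emph{consistent} if, for every edge $e$, the restriction $\alpha|_{e\cap Z}$ extends to a member of $T_e^\theta$. Restrictions of consistent assignments are consistent. We claim that a consistent $\alpha$ has at most $2N^{c(v\mid Z)}$ consistent extensions to $Z\cup\{v\}$. Let $(e,X)$ attain the minimum defining $c(v\mid Z)$. Fewer than $2^{\theta_e(X)+1}$ members of $T_e$ agree with $\alpha$ on $X$. Each consistent extension agrees on $X\cup\{v\}$ with at least $2^{\theta_e(X\cup\{v\})}$ of them, and different extensions give disjoint sets of members. The claim follows. By adding the vertices of $Z$ in an optimal order, we can therefore list all consistent assignments to $Z$ in time $f(F)N^{c(Z)+O(1)}$.

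By Lemma~\ref{lem:dec}, there is a tree decomposition in which every bag $B$ lies in a set $Z_B$ of cost at most $K=O(w\log2w)$. We may assume that it has at most $|V(F)|$ bags. We can find the best such decomposition by exhaustive search, since all costs are explicit integers divided by $\log N$. Let $Q_B$ be the set of restrictions to $B$ of the consistent assignments to $Z_B$. An assignment to $V(F)$ solves $(T_e^\theta)_e$ if and only if its restriction to each bag $B$ lies in $Q_B$. Indeed, restrictions of a solution are consistent. Conversely, each edge $e$ lies in some bag $B$, and every member of $Q_B$ restricts to a member of $T_e^\theta$.

It remains to run the usual dynamic program. Root the tree, and for $\alpha\in Q_B$ compute
\begin{equation}\label{eq:dp}
M(B,\alpha)=\prod_{B'\text{ child of }B}\ \ \sum_{\alpha'\in Q_{B'}:\ \alpha'|_{B\cap B'}=\alpha|_{B\cap B'}}M(B',\alpha').
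\end{equation}
The number of solutions is the sum of the values at the root. The running time is $f(F)N^{O(K)}$.
\end{proof}

\begin{lemma}\label{lem:upper}
Given $H$ and an $n$-vertex $\kappa$-degenerate graph $G$, one can compute $\hom(H,G)$ in time $f(H,\kappa)\cdot n^{O(w\log2w)}$, where $w=\dfw(H)$ and $f$ is computable.
\end{lemma}
\begin{proof}
Repeatedly remove a vertex of minimum degree to obtain an acyclic orientation $\vec G$ with out-degrees at most $\kappa$. Each homomorphism from $H$ to $G$ pulls this orientation back to an acyclic orientation of $H$. Hence $\hom(H,G)=\sum_{\Hdir}\hom(\Hdir,\vec G)$. For a source $s$ of $\Hdir$, let $T_{R(s)}$ be the set of homomorphisms from $\Hdir[R(s)]$ to $\vec G$. After choosing the image of $s$, we have at most $\kappa$ choices for each further vertex. So this table has at most $(\kappa+1)^{|V(H)|}n$ members and is easy to list. Every arc of $\Hdir$ lies inside some $R(s)$, so this $\FH$-instance has exactly $\hom(\Hdir,\vec G)$ solutions. Now apply Lemma~\ref{lem:alg}.
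\end{proof}

\section{Hardness Results: Proof of Lemma \ref{lem:hubs} and Theorem \ref{thm:main}}\label{sec:hard}

\begin{proof}[Proof of Lemma~\ref{lem:hubs}]
Let $w=\fw(F)$ and $k=\lceil w/16\rceil$. Let $P$ be a flow of congestion $1/w$, and let $p$ be the distribution of each of its ends. For $u,z$ in the support of $p$, write $P_{u,z}$ for $P$ conditioned to start at $u$ and end at $z$. We first show that the optimality of $P$ has the following consequence:
\begin{equation}\label{eq:fresh}
\text{if }\Pr[P\in\mathcal B]\ge\tfrac{15}{16},\text{ then some edge $e$ has }\Pr[P\in\mathcal B,\ P\cap e\ne\emptyset]\ge\tfrac1{8w}.
\end{equation}
Here $\mathcal B$ is any set of paths. Suppose that \eqref{eq:fresh} fails for $\mathcal B$. Let $A$ be the set of vertices $u$ in the support of $p$ such that $P$, conditioned to start at $u$, lies in $\mathcal B$ with probability at least $3/4$. By Markov's inequality, $p(A)\ge3/4$.

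Draw $u,u',z$ independently from $p$, and then draw $Q\sim P_{u,z}$ and $Q'\sim P_{u',z}$ independently. Each of $Q,Q'$ is distributed as $P$. For fixed $u,u'\in A$, both lie in $\mathcal B$ with probability at least $1/2$. Now modify the experiment. Draw $u,u'$ independently from $p$ conditioned on $A$, and given these, draw $(z,Q,Q')$ conditioned on $Q,Q'\in\mathcal B$. The probability of any outcome grows by a factor of at most $(4/3)^2\cdot2<4$. A path from $u$ to $u'$ inside $Q\cup Q'$ is a flow, and it meets any given edge with probability less than $4\cdot2\cdot\frac1{8w}=\frac1w$. This contradicts the definition of $w$ and proves \eqref{eq:fresh}.

We choose $e_1,\dots,e_k$ one at a time. For $i\le k$, the path $P$ misses $e_1,\dots,e_{i-1}$ with probability at least $1-(i-1)/w\ge15/16$. By \eqref{eq:fresh}, there is an edge $e_i$ such that the event
\[
\mathcal A_i=\{P\text{ meets $e_i$ but none of }e_1,\dots,e_{i-1}\}
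\]
has probability at least $1/(8w)$. These events are pairwise disjoint.

Draw $z$ from $p$. Independently, for each $i$, draw $Q_i$ from $P$ conditioned on $\mathcal A_i$, and let $b_i$ be its last vertex. Then draw $Q_i'\sim P_{b_i,z}$. Let $P_i$ be a path inside $Q_i\cup Q_i'$ from a vertex of $e_i$ to $z$. For every edge $e$, disjointness gives
\[
\sum_i\Pr[Q_i\cap e\ne\emptyset]\le8w\sum_i\Pr[\mathcal A_i,\ P\cap e\ne\emptyset]\le8.
\]
In the same way, $\sum_i\Pr[b_i=u]\le8w\,p(u)$ for every vertex $u$. Since $z$ is independent of $b_i$, this gives $\sum_i\Pr[Q'_i\cap e\ne\emptyset]\le8w\Pr[P\cap e\neq\emptyset]\le8$. Adding the two bounds completes the proof.
\end{proof}

For fixed $e_1,\dots,e_k$, the conditions in the definition of hubs form a linear program in the probabilities of the tuples of paths. So we can decide whether $F$ has $k$ hubs, and if it does, we can find a witness with rational probabilities. The next lemma uses such a witness to encode a $k$-system by local assignments, in the manner of \cite{Marx10,Marx13}. Implicit constants in it depend computably on $F$ and $k$.

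\begin{lemma}\label{lem:red}
Suppose that $F$ has $k$ hubs, and let $\Sigma$ be a $k$-system of arity $L$. In time $2^{16L}L^{O(1)}$ one can construct the following.
\begin{enumerate}
\item An $F$-instance with tables of size $O(2^{16L})$ whose solutions are in bijection with those of $\Sigma$.
\item If $F=\FH$, a $|V(H)|$-degenerate graph $G$ with $O(2^{16L})$ vertices and a homomorphism $\pi:G\to H$, such that the solutions of $\Sigma$ are in bijection with the homomorphisms $\varphi:H\to G$ satisfying $\pi\circ\varphi=\mathrm{id}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be the number of possible values of the random tuple $(P_1,\dots,P_k)$. For a variable $y$, put $I(y)=\{i:y\in Y_i\}$, and group the variables into classes according to $I(y)$. Assign a tuple to each variable so that, in a class of size $m$, a tuple of probability $q$ is used at most $qm+1$ times. Let $X_y$ be the union of the paths with indices in $I(y)$ in the tuple assigned to $y$. This set is non-empty and connected, as the paths share their last vertex.

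For $Z\subseteq V(F)$, put $Y[Z]=\{y:X_y\cap Z\ne\emptyset\}$. Then $Y_i\subseteq Y[e_i]$ for each $i$. Summing over the classes, we see that every edge $e$ satisfies
\[
|Y[e]|\le\sum_{i=1}^k|Y_i|\Pr[P_i\cap e\ne\emptyset]+2^kM\le16L+O(1).
\]
Call an assignment to $Y'\subseteq Y$ \emph{admissible} if it satisfies every constraint $i$ with $Y_i\subseteq Y'$. Restrictions of admissible assignments are admissible.

For Item 1, the value of a vertex $v$ is an assignment to $Y[\{v\}]$. The table $T_e$ consists of the tuples $(\alpha|_{Y[\{v\}]})_{v\in e}$, where $\alpha$ is admissible on $Y[e]$. In a solution of this instance, adjacent vertices of $X_y$ give $y$ the same value. As $X_y$ is connected, the solution consists of the restrictions of a unique assignment to $Y$. That assignment satisfies constraint $i$ because of the table $T_{e_i}$. Conversely, every solution of $\Sigma$ restricts to a solution of the instance.

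For Item 2, the vertices of $G$ are the pairs $(v,\alpha)$, where $v\in V(H)$ and $\alpha$ is admissible on $Y[R(v)]$. Put $\pi(v,\alpha)=v$. Each $R(v)$ lies in an edge of $\FH$, so $G$ has $O(2^{16L})$ vertices. For every arc $u\to v$ of $\Hdir$ we have $R(v)\subseteq R(u)$, and we join each $(u,\alpha)$ to $(v,\alpha|_{Y[R(v)]})$. Orienting these edges as in $\Hdir$ shows that $G$ is $|V(H)|$-degenerate.

A homomorphism $\varphi$ with $\pi\circ\varphi=\mathrm{id}$ is a choice of admissible assignments $\alpha_v$ that agree along the edges of $H$. The vertices $v$ for which $\alpha_v$ gives a value to $y$ form the set $X_y^\uparrow$, which is connected in $H$ by Observation~\ref{obs:up}. So the $\alpha_v$ are the restrictions of a unique assignment to $Y$. It satisfies constraint $i$, since $e_i=R(s)$ for some source $s$. The converse is again immediate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
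The upper bound follows from Lemma~\ref{lem:upper}. For the lower bound, put $k=\lceil w/16\rceil$. By Lemma~\ref{lem:hubs}, some $\FH$ has $k$ hubs. Given a $k$-system $\Sigma$ of arity $L$, construct $G$ and $\pi$ as in Lemma~\ref{lem:red}. If $\varphi:H\to G$ is a homomorphism and $\pi\circ\varphi$ is surjective, then $\pi\circ\varphi$ is an automorphism of $H$. Each automorphism arises from the same number of $\varphi$. So by inclusion--exclusion, the number of solutions of $\Sigma$ equals
\begin{equation}\label{eq:ie}
\frac1{|\mathrm{Aut}(H)|}\sum_{U\subseteq V(H)}(-1)^{|V(H)\setminus U|}\hom\big(H,G[\pi^{-1}(U)]\big).
\end{equation}
All graphs $G[\pi^{-1}(U)]$ are $|V(H)|$-degenerate and have $O(2^{16L})$ vertices. For every $\alpha>\xi(H)$, we can therefore evaluate \eqref{eq:ie} in time $O(2^{16\alpha L})$. Hence $\sigma(k)\le16\,\xi(H)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dich}]
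The positive statements follow from Lemma~\ref{lem:upper}. Suppose that $\dfw$ is unbounded on $\cC$. Given $j\ge2$ and an $n$-vertex graph, form a system with $j$ blocks of $\lceil\log n\rceil$ variables. For each pair of blocks, include the constraint that they encode adjacent vertices. This is a $\binom j2$-system of arity $2\lceil\log n\rceil$, and its number of solutions is $j!$ times the number of $j$-cliques.

By Lemma~\ref{lem:hubs}, some $H\in\cC$ has an orientation for which $\FH$ has $\binom j2$ hubs (surplus hubs can be discarded). By Lemma~\ref{lem:red} and \eqref{eq:ie}, we can count the $j$-cliques by computing $\hom(H,\cdot)$ on $2^{|V(H)|}$ graphs, each $|V(H)|$-degenerate and with $O(n^{32})$ vertices. If $\xi$ is bounded on $\cC$, this contradicts Conjecture~\ref{conj:clique}. If $\cC$ is recursively enumerable, then $H$ and the hubs can be computed from $j$. We then have a parameterized Turing reduction from counting cliques, which is $\sW$-complete \cite{FG}.
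\end{proof}

\section{Monotone Circuits: Proof of Theorem \ref{thm:mono}}\label{sec:mono}

We use a standard property of monotone circuits (see \cite{JS} and \cite[Chapter 3]{SY}). If a homogeneous polynomial of fixed degree $k\ge3$ has a monotone circuit of size $m$, then it is a sum of $O(m)$ products $gh$, where $g,h$ have non-negative coefficients and $k/3\le\deg g\le2k/3$.

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
For the upper bound, run the algorithm of Section~\ref{sec:alg} with one change. In \eqref{eq:dp}, multiply $M(B,\alpha)$ by $x_{v,\alpha(v)}$ for each vertex $v$ whose topmost bag is $B$. For a fixed $G$, the additions and multiplications performed on these values form a monotone circuit for $\Hom_{H,G}$.

For the lower bound, put $k=\lceil w/16\rceil\ge3$, and choose $\Hdir$ with hubs $e_i=R(s_i)$, $1\le i\le k$. For each pair $\{i,j\}$, take a block of $\ell$ variables that belongs to $Y_i$ and $Y_j$ only. Let all constraints be trivially true. This is a $k$-system of arity $L=(k-1)\ell$. Let $G$ be the graph given by Lemma~\ref{lem:red}. It has $n$ vertices, where $2^L\le n=O(2^{16L})$. Substitute $0$ for $x_{u,(v,\alpha)}$ when $u\ne v$, and substitute $\prod_{i:\,s_i=v}z_{i,\alpha|_{Y_i}}$ for $x_{v,(v,\alpha)}$. This increases the size of a circuit by at most a constant factor, and it turns $\Hom_{H,G}$ into
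\[
\Phi=\sum_{\alpha\in\{0,1\}^Y}\ \prod_{i=1}^kz_{i,\alpha|_{Y_i}}.
\]
Write $\Phi$ as a sum of non-zero products $gh$ as above. There is no cancellation, so every monomial of $g$ times every monomial of $h$ is a monomial of $\Phi$. Hence all monomials of $g$ use the same set $I$ of first indices, and those of $h$ use its complement. It also follows that all monomials of $gh$ give the same values to the blocks $\{i,j\}$ with $i\in I$ and $j\notin I$. These blocks contain $|I|(k-|I|)\ell\ge2kL/9$ variables. So $gh$ covers at most a $2^{-2kL/9}$ fraction of the monomials of $\Phi$. The circuit therefore has size $\Omega(2^{2kL/9})=\Omega(n^{k/72})$, and $k/72\ge w/1152$.
\end{proof}

We now show that neither exponent can be improved. First let $H$ be the $1$-subdivision of $K_k$, $k\ge3$. Make the subdividing vertices sources, and join two independent uniform branch vertices by a shortest path. This flow has congestion at most $4/k$, so $w\ge k/4$. Summing over the images of the branch vertices gives monotone circuits of size $O(n^k)=n^{O(w)}$.

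Next let $H$ be the $1$-subdivision of a cubic graph $H_0$ with $k$ vertices and treewidth $\Omega(k)$, such as an expander. Take an optimal flow $P$ using paths of $H$. Each vertex lies on $P$ with probability at most $1/w$, so $\Ex|P|=O(k/w)$. Since $H$ has maximum degree $3$, the ends of $P$ are within distance $r$ with probability at most $3^{r+1}/w$, so $\Ex|P|=\Omega(\log2w)$. Thus $w\log2w=O(k)$. Let $G$ be the $1$-subdivision of the $m$-fold blow-up of $H_0$, which is $2$-degenerate and has $n=O(m^2)$ vertices. A substitution of variables and constants turns $\Hom_{H,G}$ into
\[
\sum_{\psi:V(H_0)\to[m]}\ \prod_{uv\in E(H_0)}z_{uv,\psi(u),\psi(v)}.
\]
Komarath, Pandey and Rahul \cite{KPR} proved that this polynomial needs monotone circuits of size $\Omega(m^{\mathrm{tw}(H_0)+1})$, which here is $n^{\Omega(w\log2w)}$.

\section{Two Families of Patterns: Proof of Theorems \ref{thm:tau} and \ref{thm:grid}}\label{sec:ex}

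For $d\ge1$, define $H_d$ as follows. Its \emph{nodes} are the dyadic intervals $[j2^{-i},(j+1)2^{-i})$ with $0\le i\le d$ and $0\le j<2^i$. We call $i$ the \emph{level} and $j$ the \emph{index} of the node. Two nodes are adjacent if one contains the other. In addition, for every two nodes of the same level whose indices differ by $1$, $2$ or $3$, we add a new vertex, called a \emph{link}, adjacent to these two nodes only. Theorem~\ref{thm:tau} follows from Theorem~\ref{thm:main} and the next two lemmas.

\begin{lemma}
$\tau_1(H_d)\ge(d+1)/2$.
\end{lemma}
\begin{proof}
Direct each link to its two neighbours, and each node to the nodes containing it. Let $F$ be the reachability hypergraph of this orientation. The nodes in an edge of $F$ form at most two chains under inclusion. So it suffices to show that every tree decomposition of $F$ has a bag with $d+1$ pairwise disjoint nodes. Such a bag cannot be covered by fewer than $(d+1)/2$ edges, even fractionally.

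For $1\le i\le d$, an \emph{$i$-selector} is a set of nodes of level $i$ that contains exactly one half of each node of level $i-1$. The indices of consecutive members differ by at most $3$, so selectors are connected in $F$. Any two selectors intersect or contain adjacent vertices of $F$. For two $i$-selectors this holds because the halves of a node share a link. For $i<i'$, every node of level $i$ contains a member of every $i'$-selector. Hence the bags meeting a given selector form a subtree, and any two of these subtrees intersect. By the Helly property of subtrees, some bag meets all selectors.

For each $1\le i\le d$, this bag contains both halves of some node of level $i-1$, since otherwise some $i$-selector avoids it. These $2d$ halves and their ancestors form a subtree of the binary tree of nodes. It has at least $d$ vertices with two children, and hence at least $d+1$ leaves. The leaves are pairwise disjoint and belong to the bag.
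\end{proof}

\begin{lemma}
$\dfw(H_d)\le11340$.
\end{lemma}
\begin{proof}
Fix an acyclic orientation and a flow $P$ of congestion $\varepsilon$, with ends $a,b$. By Observation~\ref{obs:up}, we may assume that $P$ is a path of $H_d$. In every clique, some vertex reaches all the others. So $P$ meets any given clique of $H_d$ with probability at most $\varepsilon$. Put $\eta=1/126$. We show that $\varepsilon\ge\eta/90$, and we may assume that $\varepsilon\le\eta/4$.

Define the \emph{base} $\beta(v)$ to be $v$ if $v$ is a node, and the neighbour of $v$ with smaller index if $v$ is a link. Each node is the base of at most four vertices. For a node $u$, put $m(u)=\Pr[\beta(a)\subseteq u]$. The node $[0,1)$ has $m=1$. Let $\ell$ be the largest level containing a node $u^*$ with $m(u^*)\ge\eta$. Then every node $u$ of level $\ell$ has $m(u)\le2\eta+4\varepsilon\le3\eta$.

Let $J_r$ be the union of the nodes of level $\ell$ whose index differs from that of $u^*$ by at most $r$. Say that a node is \emph{inside $J_r$} if it has level at least $\ell$ and is contained in $J_r$. If a node is inside $J_r$, then every node sharing a link with it is inside $J_{r+3}$. The probability that $\beta(b)$ is inside $J_{10}$ is at most $21\cdot3\eta=1/2$. Hence, with probability at least $\eta/2$, the node $\beta(a)$ is inside $J_0$ and $\beta(b)$ is not inside $J_{10}$. We claim that in this event the nodes of $P$ cover a subset of $J_7$ of measure at least $2^{-\ell}/3$.

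Since $a\ne b$ and links are pairwise non-adjacent, $P$ contains a node. Let $u_1,\dots,u_q$ be its nodes in order. Consecutive ones are nested or share a link. The node $u_1$ equals $\beta(a)$ or shares a link with it, so it is inside $J_3$. Similarly, $u_q$ is not inside $J_7$. Let $u_{i+1}$ be the first node that is not inside $J_7$.

\smallskip\noindent\textbf{Case 1:} $u_i$ and $u_{i+1}$ are nested. Then $u_{i+1}$ contains $u_i$ and has level less than $\ell$. So it covers a whole node of level $\ell$ in $J_7$.

\smallskip\noindent\textbf{Case 2:} $u_i$ and $u_{i+1}$ share a link. Then $u_i$ is inside $J_7$ but not inside $J_4$, so the intervals $u_1$ and $u_i$ are at distance at least $2^{-\ell}$. For a node $u$, let $3u$ be the closed interval with the same centre and three times the length. If two nodes are nested or share a link, their tripled intervals intersect. So $3u_1\cup\dots\cup3u_i$ is an interval of length at least $2^{-\ell}$. The maximal members of $\{u_1,\dots,u_i\}$ are pairwise disjoint, and their tripled intervals cover this union. Thus $u_1\cup\dots\cup u_i\subseteq J_7$ has measure at least $2^{-\ell}/3$.

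\smallskip
This proves the claim. Now pick $y\in J_7$ uniformly and independently of $P$. As $J_7$ has measure at most $15\cdot2^{-\ell}$, the point $y$ lies in a node of $P$ with probability at least $\frac\eta2\cdot\frac1{45}$. For each fixed $y$, the nodes containing $y$ form a clique. Hence $\varepsilon\ge\eta/90=1/11340$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
For $k\ge2$, let $H'_k$ consist of a path $p_1,\dots,p_{2^k-1}$ and \emph{apices} $z_0,\dots,z_{k-1}$, where $p_t$ is adjacent to $z_i$ if and only if $2^i$ is the largest power of $2$ dividing $t$. Let $\cC$ be the class of these graphs.

As observed in \cite{Bonamy}, $H'_k$ has no two disjoint cycles without an edge between them. To see this, suppose that it has. Both cycles contain apices. Let $z_i$ be the apex of least index on their union. Each $p_t$ is adjacent to only one apex, so the cycle avoiding $z_i$ contains a segment $p_t,\dots,p_{t'}$ with $t<t'$ whose ends are adjacent to apices of index greater than $i$. Then $2^{i+1}$ divides $t$ and $t'$, so $p_{t+2^i}$ lies on this segment. But $p_{t+2^i}$ is adjacent to $z_i$, a contradiction. The $5\times5$ grid has two such cycles, and so does every graph containing it as an induced minor.

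By Corollary~\ref{cor:dich}, it remains to show that $\dfw(H'_k)$ is unbounded. Direct each $p_t$ to its apex, and each edge of the path from its even end to its odd end. Then every set $R(v)$ has at most five vertices. Choose two apices independently and uniformly. If they coincide, take the one-vertex path. If they are $z_i$ and $z_j$ with $i<j$, join them by the path $z_j,p_{2^j},p_{2^j+1},\dots,p_{2^j+2^i},z_i$. The vertex $z_j$ and the vertices $p_t$ with $2^j\le t<2^{j+1}$ are used only when $z_j$ is an end. So each vertex is used with probability at most $2/k$, and $\dfw(H'_k)\ge k/10$.
\end{proof}

\section{Proof of Theorem \ref{thm:csp}}\label{sec:general}

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
Let $P$ be a flow of congestion $1/w$ whose ends have distribution $p$. By taking shortcuts, we may assume that $P$ is always an induced path, and so has at most two vertices in any edge. Then $\nu(v)=\frac w2\Pr[v\in P]$ is a fractional independent set, that is, it defines an edge-dominated modular function. Every tree decomposition has a bag $B$ such that $p(C)\le1/2$ for all components $C$ of $F-B$. The path $P$ misses $B$ with probability at most $\sum_Cp(C)^2\le1/2$. Hence $\nu(B)\ge w/4$, and $\adw(F)\ge w/4$. (If $B$ is a union of $t$ edges, we also get $t/w\ge1/2$. This proves that $\dfw(H)\le2\tau_1(H)$.)

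The inequality $\adw(F)\le\subw(F)$ holds by definition. To bound $\subw(F)$, we may treat each component separately, so assume that $F$ is connected. Given an edge-dominated submodular function $b$, put
\[
c(v\mid Z)=b\big((Z\cap\Gamma(v))\cup\{v\}\big)-b\big(Z\cap\Gamma(v)\big).
\]
Submodularity gives (C1), and the sum in (C2) telescopes to $b(Z)\le1$. Submodularity also gives $b(Z)\le c(Z)$ for every $Z$. As $b$ is monotone, Lemma~\ref{lem:dec} yields a tree decomposition with $b(B)=O(w\log2w)$ for all bags $B$.

It follows that $\subw$ is bounded on $\mathcal F$ if and only if $\fw$ is. In that case Lemma~\ref{lem:alg} gives fixed-parameter tractability. Otherwise we reduce from counting cliques as in the proof of Corollary~\ref{cor:dich}, using Item 1 of Lemma~\ref{lem:red}.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:round}}

The argument follows \cite[Section 5]{Marx13}. We order the vertices so that closing a level set of $g$ under earlier neighbours enlarges it only slightly on average.

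\begin{proof}[Proof of Lemma~\ref{lem:round}]
For each vertex $v$, let $r(v)\in\{2^i:i\in\mathbb Z\}$ satisfy $x(v)\le r(v)<2x(v)$, and put $j(v)=\lfloor g(v)/r(v)\rfloor$. Order $V$ by decreasing $r(v)$, then by the residue of $j(v)$ in $\{0,1,2\}$ modulo $3$, and break the remaining ties arbitrarily. Call a path \emph{increasing} if its vertices appear in this order.

We claim that if an increasing path leads from $v$ to $u$, then $|g(u)-g(v)|\le14r(v)$. The vertices of the path with a given value $r$ form a segment. A step within this segment changes $g$ by at most $2r$, and hence changes $j$ by at most $2$. So $j$ changes only when its residue modulo $3$ does, which happens at most twice. Over the whole segment, $j$ therefore changes by at most $4$, and $g$ by at most $5r$. The step leaving the segment changes $g$ by at most $2r$. Summing $7r$ over $r=r(v),r(v)/2,\dots$ proves the claim.

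Let $S_t$ be the set of vertices $v$ from which an increasing path, possibly of length zero, leads to a vertex $u$ with $|g(u)-t|\le x(u)$. Every $v\notin S_t$ has $|g(v)-t|>x(v)$. By the assumption on $g$, two such vertices with values on opposite sides of $t$ are not adjacent. This gives the statement about components.

If $v\in S_t$, with $u$ as above, then $x(u)\le r(u)\le r(v)$, and the claim gives $|g(v)-t|\le15r(v)\le30x(v)$. So $\{t:v\in S_t\}$ is a finite union of intervals of total length at most $60x(v)$. Put $\nu(v)=c(v\mid V_{<v})$, which is a fractional independent set by Fact~\ref{fact:cost}. If $v\in S_t$, then all neighbours of $v$ that precede it are also in $S_t$. By (C1), we have $c(v\mid S_t\cap V_{<v})\le\nu(v)$, and hence $c(S_t)\le\nu(S_t)$. We conclude that
\[
\int_{\mathbb R}c(S_t)\,dt\le60\sum_v\nu(v)x(v)=60\sum_es(e)\nu(e)\le60.\qedhere
\]
\end{proof}

\end{document}
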